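\documentclass[12pt,oneside]{amsart}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\def\A{\mathcal A}
\def\B{\mathcal B}
\def\P{\mathcal P}
\def\T{\mathcal T}
\def\R{\mathbb R}
\def\E{\mathbb E}
\def\dist{\operatorname{dist}}
\def\e{\epsilon}
\def\a{\alpha}
\def\b{\beta}
\def\g{\gamma}
\def\la{\lambda}
\def\La{\Lambda}
\def\f{\varphi}

\begin{document}

\title[Periodic maximization and the Hunt--Ott conjecture]
{Periodic maximization over hyperbolic systems and the Hunt--Ott conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study H\"older continuous cocycles over hyperbolic dynamical systems. The
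maximal growth rate of such a cocycle can be approximated using periodic orbits,
and we ask whether it is attained on one of them. For real-valued cocycles, Hunt
and Ott conjectured in 1996 that this happens with probability one. We prove
their conjecture, in the sense of prevalence, for H\"older functions of every
exponent, for Lipschitz functions, and for $C^1$ functions. The base can be any
subshift of finite type, expanding map, or locally maximal hyperbolic set. Over
diffeomorphisms we also obtain the result in classes $C^r$ with $r>1$, including
$C^2$ for area-preserving Anosov diffeomorphisms of the two-torus. The main new
tool is an estimate for nearly maximizing measures of a Gaussian perturbation.
As a corollary, for almost every rescaling of a Banach cocycle with a
sufficiently dominated direction, the maximal Lyapunov exponent is attained on a
unique periodic orbit.
\end{abstract}

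\maketitle

\section{Introduction and statements of the results}

Periodic orbits of a hyperbolic system control much of the asymptotic behavior
of a H\"older continuous cocycle over it. For matrix cocycles, the Lyapunov
exponents of any ergodic measure are limits of exponents of periodic orbits
\cite{K}. For cocycles of operators on a Banach space, the upper and lower
exponents are limits of growth rates of norms along periodic orbits \cite{KS}.
In both settings the maximal growth rate of the cocycle is recovered from the
periodic data by passing to a limit.

It is natural to ask whether the limit is needed, that is, whether the maximal
growth rate is attained on a single periodic orbit. This can fail for a pair of
$2\times2$ matrices \cite{BM}, and even for the real-valued cocycles generated
by $\cos2\pi(x-t)$ over the doubling map. In the latter family, however, it
fails only for a set of $t$ of measure zero \cite{Bo}. Based on numerical
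experiments, Hunt and Ott \cite{HO} conjectured that for a chaotic system and a
typical function, in the sense of probability, the maximal time average is
attained on a periodic orbit. This has been one of the guiding problems of
ergodic optimization, and we refer to the surveys \cite{B,J} for its history.

In this paper we prove the conjecture for H\"older, Lipschitz, and $C^1$
functions over uniformly hyperbolic systems. We start by listing the properties
of the base that enter the proof.

\begin{definition}\label{hyp}
Let $f$ be a Lipschitz map of a compact metric space $X$. We call $(X,f)$ a
{\em hyperbolic system} if there are constants $D\ge1$, $\g>0$, and
$0<\delta_0\le1/e$ with the following properties.
\begin{itemize}
\item[(H1)] If $\dist(f^ix,f^iy)\le\delta_0$ for $i=0,\dots,k$, then for these $i$
$$
\dist(f^ix,f^iy)\le D\max\{\dist(x,y),\,\dist(f^kx,f^ky)\}\,e^{-\g\min\{i,\,k-i\}}.
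$$
\item[(H2)] Let $\e\le\delta_0$ and let $x_0,\dots,x_{k-1},x_k=x_0$ be a
{\em closed $\e$-pseudo-orbit of length $k$}, i.e. $\dist(fx_i,x_{i+1})\le\e$ for
$0\le i<k$. Then there is a point $p=f^kp$ with $\dist(f^ip,x_i)\le D\e$ for all $i$.
\item[(H3)] Every ball in $X$ can be covered by at most $D$ balls of half the radius.
\end{itemize}
\end{definition}

Examples include one-sided and two-sided subshifts of finite type with the usual
metrics, expanding maps of compact manifolds, Anosov diffeomorphisms, and
restrictions of diffeomorphisms to locally maximal hyperbolic sets
\cite[Section 6.4]{KH}. We assume neither invertibility nor transitivity.

\begin{definition}\label{max}
For a continuous function $\f:X\to\R$ we set $\b(\f)=\max_\mu\int\f\,d\mu$, where
$\mu$ ranges over the $f$-invariant Borel probability measures. A measure
attaining the maximum is called {\em maximizing}. We say that $\f$ is
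{\em periodically maximized} if it has exactly one maximizing measure and this
measure is supported on a periodic orbit.
\end{definition}

Thus $\b(\f)$ is the maximal Lyapunov exponent of the scalar cocycle generated
by $e^\f$. As in \cite{BZ,B}, we interpret ``typical'' using the following
substitute for full Lebesgue measure in infinite dimensions, taken from \cite{HSY}.

\begin{definition}\label{prev}
A Borel subset $S$ of a Banach space $W$ is {\em prevalent} if there is a
compactly supported Borel probability measure $\mathfrak m$ on $W$ such that for
every $\f\in W$ we have $\f+\psi\in S$ for $\mathfrak m$-almost every $\psi$.
\end{definition}

Prevalent sets are dense, and in finite dimensions they are precisely the Borel
sets of full measure. For $0<\a\le1$ we write $C^\a(X)$ for the Banach space of
real-valued $\a$-H\"older functions on $X$, where $\a=1$ corresponds to Lipschitz
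functions. Our main result is the following.

\begin{theorem}\label{main}
Let $(X,f)$ be a hyperbolic system and let $0<\a\le1$. Then the periodically
maximized functions form a prevalent subset of $C^\a(X)$.

More precisely, for the random series $\psi_\xi$ defined in \eqref{psi} with
$r=\a$, and for every $\f\in C^\a(X)$, the function $\f+\psi_\xi$ is almost surely
periodically maximized.
\end{theorem}

The topological counterpart of this statement, which was studied by Yuan and
Hunt \cite{YH}, is known. Contreras \cite{C} proved that over an expanding map
periodic maximization holds on an open and dense set of Lipschitz functions.
Huang, Lian, Ma, Xu, and Zhang \cite{HLMXZ} extended this to hyperbolic systems
and to $C^1$ functions. These proofs use a perturbation tailored to a periodic
orbit that depends on the function, and they do not estimate the measure of the
exceptional set.

In the probabilistic direction, Morris \cite{M2} showed that uniqueness of the
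maximizing measure is prevalent. Bochi and Zhang \cite{BZ} proved prevalence of
periodic maximization for functions on the one-sided shift whose variations decay
super-exponentially, and Ding, Li, and Zhang \cite{DLZ} weakened the required rate.
Gao, Shen, and Zhang \cite{GSZ} proved it for smooth functions over real analytic
expanding maps of the circle. To our knowledge, the statement of Theorem
\ref{main} was open already for the full shift on two symbols.

We also obtain results for differentiable functions. In the next theorem $C^1(M)$
and $C^2(M)$ have their usual meaning, and for $1<r<2$ the space $C^r(M)$ consists
of functions with $(r-1)$-H\"older derivative. Maximizing measures are those of the
restriction to $X$.

\begin{theorem}\label{smooth}
Let $X$ be a subset of a compact Riemannian manifold $M$ and let $(X,f)$ be a
hyperbolic system with respect to the induced distance.
\begin{itemize}
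\item[{\bf(i)}] The periodically maximized functions are prevalent in $C^1(M)$.
\item[{\bf(ii)}] If $f$ is the restriction of a $C^2$ diffeomorphism of $M$ to a
locally maximal hyperbolic set $X$, then there is $r_0>1$ such that they are
prevalent in $C^r(M)$ for every $r\in[1,r_0]$.
\item[{\bf(iii)}] If $f$ is an area-preserving $C^\infty$ Anosov diffeomorphism of
$X=M=\mathbb T^2$, then one can take $r_0=2$.
\end{itemize}
\end{theorem}

For $r>1$ we are not aware of an earlier proof even of density in the setting of
(ii) and (iii).

The proofs have three ingredients. The first is the existence of short periodic
orbits that are nearly maximizing. This goes back to Bressaud and Quas \cite{BQ},
and we need a sharper form of their estimate, Proposition \ref{rate}. The second
is the device of cutting a periodic orbit in two at a close return, which we take
from \cite{C,HLMXZ}. The third, Proposition \ref{gauss}, is the new one, and it
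replaces the tailored perturbation. It says that after a Gaussian perturbation
every nearly maximizing measure is close to the maximizing one at each small
scale. It is similar in spirit to the isolation lemma \cite{MVV} and to the gap
estimates in \cite{BZ}. The point is that the loss in our estimate is only
polynomial in the logarithm of the number of random parameters. This is what
allows us to work with an exponentially decaying perturbation.

\vskip.1cm
We now return to linear cocycles. Let $V$ be a Banach space, let $GL(V)$ be the
group of invertible bounded operators on $V$, and let $A:X\to GL(V)$ be
$\a$-H\"older. The cocycle $\A$ generated by $A$ is given by
$\A^n_x=A(f^{n-1}x)\cdots A(x)$. For an ergodic measure $\mu$, its upper and lower
Lyapunov exponents are the almost everywhere limits
$$
\la(\A,\mu)=\lim_{n\to\infty}\frac1n\log\|\A^n_x\|\quad\text{and}\quad
\chi(\A,\mu)=\lim_{n\to\infty}\frac1n\log\|(\A^n_x)^{-1}\|^{-1}.
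$$
Suppose that $f^{-1}$ exists and has a Lipschitz constant $\La_->1$. We say that $\A$
has an {\em $\a$-dominated direction} if there is a continuous invariant splitting
$V=E_x\oplus F_x$ with $\dim E_x=1$ and constants $C$ and $\theta<\La_-^{-\a}$ such that
\begin{equation}\label{dom}
\|\A^n_x|_{F_x}\|\le C\,\theta^n\,\|\A^n_x|_{E_x}\|\quad\text{for all }x\in X\text{ and }n\ge1.
\end{equation}
For example, a H\"older cocycle of matrices with positive entries has an
$\a$-dominated direction for all sufficiently small $\a$.

\begin{corollary}\label{cocycles}
Let $(X,f)$ be a hyperbolic system with Lipschitz inverse and let $\A$ be an
$\a$-H\"older $GL(V)$-valued cocycle over $f$. Suppose that either
\begin{itemize}
\item[{\bf(i)}] $\A$ has an $\a$-dominated direction, or
\item[{\bf(ii)}] $\dim V<\infty$ and $\la(\A,\mu)=\chi(\A,\mu)$ for every ergodic $\mu$.
\end{itemize}
Then for a prevalent set of $\psi\in C^\a(X)$ the cocycle $\B$ generated by $e^\psi A$
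has a unique ergodic measure with maximal upper exponent. This measure is supported
on the orbit of a periodic point $p=f^kp$, and
$$
\lim_{n\to\infty}\,\sup_{x\in X}\|\B^n_x\|^{1/n}=(\text{spectral radius of }\,\B^k_p)^{1/k}.
$$
\end{corollary}

By \cite[Theorem 1.4]{KS}, the equality of exponents in (ii) holds if the
quantities $\|\A^k_p\|\,\|(\A^k_p)^{-1}\|$ are bounded over all periodic points
$p=f^kp$. In infinite dimensions some assumption on $\A$ is necessary. Indeed, for
the cocycle in \cite[Proposition 1.5]{KS}, which comes from an example of Gurvits
\cite{Gu}, the maximal exponent is strictly larger than the supremum of the periodic
ones. This inequality persists after multiplication by $e^\psi$ with small $\psi$.

\begin{remark}
The experiments in \cite{HO} concern families of functions. By Fubini's theorem,
Theorem \ref{main} implies that for any continuous finite-parameter family
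$\f_t\in C^\a(X)$ and almost every $\xi$, the function $\f_t+\psi_\xi$ is
periodically maximized for Lebesgue almost every $t$. Our method does not cover
$C^r$ functions with large $r$, nor arbitrary matrix cocycles.
\end{remark}

Section 2 contains the deterministic estimates for periodic orbits, and Section 3
the construction and properties of the random perturbation. Theorem \ref{main} is
proved in Section 4, and Theorem \ref{smooth} and Corollary \ref{cocycles} in Section 5.


\section{Maximizing measures and their periodic approximation}

In this section we fix a hyperbolic system $(X,f)$ and an $\a$-H\"older function
$\f$, and we write $\b=\b(\f)$ and $S_k\f=\sum_{i=0}^{k-1}\f\circ f^i$. The letter
$C$ stands for constants that depend only on these data and on the maximizing
measure fixed below.

For a periodic orbit $O$ we denote by $|O|$ the number of its points and by $\mu_O$
the invariant probability measure on it. The {\em deficit} of $O$ is
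$$
\Delta(O)=|O|\,\b-\sum_{x\in O}\f(x)\ge0.
$$
It vanishes if and only if $\mu_O$ is maximizing. If $p=f^kp$ lies on $O$, then
$|O|$ divides $k$, and hence
\begin{equation}\label{multiple}
0\le\Delta(O)\le k\b-S_k\f(p).
\end{equation}
By (H1) and compactness, there are finitely many periodic orbits of each period.

\begin{lemma}\label{closing}
Let $\delta_1=\delta_0/(2D)$. If $\e=\dist(x,f^kx)\le\delta_1$, then there is a
point $p=f^kp$ such that
\begin{equation}\label{close}
\dist(f^ix,f^ip)\le2D^2\e\,e^{-\g\min\{i,\,k-i\}}\quad\text{for }i=0,\dots,k.
\end{equation}
In particular, $|S_k\f(x)-S_k\f(p)|\le C\e^\a$.
\end{lemma}

\begin{proof}
Applying (H2) to $x,fx,\dots,f^{k-1}x,x$ we obtain $p=f^kp$ with
$\dist(f^ix,f^ip)\le2D\e\le\delta_0$ for $i=0,\dots,k$. Now \eqref{close} follows
from (H1), and the last claim follows by summing a geometric series.
\end{proof}

The following property describes the cost of cutting a periodic orbit at a close
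return. We allow a logarithmic factor because it appears in the proof of Theorem
\ref{smooth}(iii).

\begin{definition}\label{split}
We say that $\f$ has the {\em splitting property with exponent $r>0$} if there is a
constant $C$ such that the following holds. Whenever a periodic orbit $O$ contains
two distinct points at distance $\e\le\delta_1$, there is a periodic orbit $O'$ with
$$
|O'|\le|O|/2\quad\text{and}\quad\Delta(O')\le\Delta(O)+C\e^r\log(1/\e).
$$
\end{definition}

\begin{lemma}\label{holder split}
An $\a$-H\"older function has the splitting property with exponent $\a$.
\end{lemma}

\begin{proof}
Let $x,y\in O$ be the two points. Then $y=f^kx$ and $x=f^{k'}y$, where $k,k'\ge1$
and $k+k'=|O|$. Let $p=f^kp$ and $p'=f^{k'}p'$ be given by Lemma \ref{closing} for
these two orbit segments, and let
\begin{equation}\label{R}
R=\big(S_k\f(x)-S_k\f(p)\big)+\big(S_{k'}\f(y)-S_{k'}\f(p')\big).
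\end{equation}
Then
$$
\big(k\b-S_k\f(p)\big)+\big(k'\b-S_{k'}\f(p')\big)=\Delta(O)+R .
$$
Both terms on the left are nonnegative, and $\min\{k,k'\}\le|O|/2$. By
\eqref{multiple}, the orbit of $p$ or of $p'$ is an orbit $O'$ with $|O'|\le|O|/2$ and
$\Delta(O')\le\Delta(O)+R$. Finally, $|R|\le C\e^\a$ by Lemma \ref{closing}.
\end{proof}

For the rest of the section we fix an ergodic maximizing measure $\mu$ and denote
its support by $Z$. Such a measure exists since almost every ergodic component of a
maximizing measure is maximizing. The next lemma is a standard consequence of the
Ma\~n\'e lemma. We include a direct proof, in which the use of recurrence follows
Morris \cite{M1}.

\begin{lemma}\label{cob}
There is an $\a$-H\"older function $u$ on $Z$ such that $\f-\b=u\circ f-u$ on $Z$.
If $Z$ contains a closed $\e$-pseudo-orbit of length $k$ with $\e\le\delta_0$, then
there is a periodic orbit $O$ with
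\begin{equation}\label{pseudo}
|O|\le k\quad\text{and}\quad\Delta(O)\le Ck\,\e^\a.
\end{equation}
\end{lemma}

\begin{proof}
Let $g=\f-\b$. By Lemma \ref{closing} and \eqref{multiple},
\begin{equation}\label{upper}
S_kg(y)\le C\dist(y,f^ky)^\a\quad\text{whenever }\dist(y,f^ky)\le\delta_1.
\end{equation}
Since $\mu$ is ergodic and $\int g\,d\mu=0$, Atkinson's theorem \cite{At} applies,
after passing to the natural extension if $f$ is not invertible. It states that for
any measurable set $B$ and any $\eta>0$, almost every $y\in B$ has infinitely many
$N\ge1$ with $f^Ny\in B$ and $|S_Ng(y)|<\eta$. Taking $B$ from a countable base, we
see that for almost every $y$ there are $N_l\to\infty$ with $f^{N_l}y\to y$ and
$S_{N_l}g(y)\to0$.

Suppose that $y$ is such a point and $\dist(y,f^ky)<\delta_1$. We apply \eqref{upper}
to the segment from $f^ky$ to $f^{N_l}y$ and obtain, for large $l$,
$$
S_kg(y)=S_{N_l}g(y)-S_{N_l-k}\,g(f^ky)\ge S_{N_l}g(y)-C\dist(f^ky,f^{N_l}y)^\a.
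$$
Letting $l\to\infty$ and using \eqref{upper} again, we get
$|S_kg(y)|\le C\dist(y,f^ky)^\a$.

We choose $x\in Z$ whose forward orbit is dense in $Z$ and consists of such points,
and we set $u(f^ix)=S_ig(x)$. The last estimate shows that $u$ is well defined and
$\a$-H\"older at distances less than $\delta_1$. Hence it extends to an $\a$-H\"older
function on the compact set $Z$, and $g=u\circ f-u$ on $Z$ by continuity.

For a closed $\e$-pseudo-orbit $(x_i)$ in $Z$ we have
$$
\Big|\sum_{i=0}^{k-1}g(x_i)\Big|=\Big|\sum_{i=0}^{k-1}\big(u(fx_i)-u(x_{i+1})\big)\Big|\le Ck\,\e^\a .
$$
The point $p$ given by (H2) then satisfies $|S_kg(p)|\le Ck\,\e^\a$, and
\eqref{pseudo} follows from \eqref{multiple}.
\end{proof}

To find short closed pseudo-orbits we use a version of the counting argument of
Bressaud and Quas \cite{BQ}, with topological entropy replaced by mutual information.
Below $H$ denotes the Shannon entropy, and a loop counts as a cycle of length one.

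\begin{lemma}\label{girth}
Let $S$ be a finite set and let $Q$ be a probability distribution on $S\times S$ whose
two marginals are both equal to $\pi$. Let $I=2H(\pi)-H(Q)$. Then the directed graph
with edges $\{(s,s'):Q(s,s')>0\}$ has a cycle of length at most $e^{I+1}+1$.
\end{lemma}

\begin{proof}
Suppose that there is no cycle of length at most $N$, where $N\ge2$. Let
$(Y_1,\dots,Y_N)$ be the stationary Markov chain in which consecutive pairs have
distribution $Q$. Its entropy is $NH(\pi)-(N-1)I$. Almost surely, the vertices
$Y_1,\dots,Y_N$ are distinct and span an acyclic subgraph. An acyclic graph has at most
one directed path through all its vertices, so the sequence $(Y_1,\dots,Y_N)$ is
determined by the set of its terms. Therefore, permuting the terms by an independent
uniformly distributed permutation increases the entropy by exactly $\log N!$. Each term
of the permuted sequence has distribution $\pi$, so its entropy is at most $NH(\pi)$.
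We conclude that $\log N!\le(N-1)I$. Since $N!\ge(N/e)^{N-1}$, this gives $N\le e^{I+1}$.
\end{proof}

We measure the quality of periodic approximation by the quantities
\begin{equation}\label{Lj}
\Delta_j=\min\{\Delta(O):\,|O|\le2^j\}\quad\text{and}\quad L_j=-\log\Delta_j .
\end{equation}
They are defined as soon as there is an orbit with $|O|\le2^j$. The sequence $L_j$ is
nondecreasing, and it takes the value $+\infty$ exactly when some periodic measure is
maximizing. The result of \cite{BQ} corresponds to $L_j/j\to\infty$. We need an
additional logarithmic factor along a subsequence.

\begin{proposition}\label{rate}
$\ \displaystyle\limsup_{j\to\infty}\frac{L_j}{j\log j}=\infty$.
\end{proposition}

\begin{proof}
Let $\mathcal Q$ be a finite Borel partition of $Z$ into sets of diameter at most
$\delta_0$. We set $\mathcal Q^n=\bigvee_{i=0}^{n-1}f^{-i}\mathcal Q$,
$\,H_n=H_\mu(\mathcal Q^n)$, and $I_n=2H_n-H_{2n}\ge0$. The series
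$$
\sum_{s\ge0}\frac{I_{2^s}}{2^{s+1}}=\sum_{s\ge0}\Big(\frac{H_{2^s}}{2^s}-\frac{H_{2^{s+1}}}{2^{s+1}}\Big)\le H_1
$$
converges, while $\sum1/s$ diverges. Hence for any $\eta>0$ there are arbitrarily large
$n=2^s$ with $I_n\le\eta n/\log n$.

For such $n$ we apply Lemma \ref{girth} to the set of atoms of $\mathcal Q^n$ and the
distribution $Q(B,B')=\mu(B\cap f^{-n}B')$, for which $I=I_n$. We obtain a cycle
$B_0,\dots,B_{\ell-1},B_\ell=B_0$ with $\ell\le e^{I_n+1}+1$. We choose points
$y_i\in B_i\cap f^{-n}B_{i+1}$ and set $y_\ell=y_0$. The points $f^ny_i$ and $y_{i+1}$ lie
in the same atom of $\mathcal Q^n$, so (H1) yields
$$
\dist(f^{3n/2}y_i,\,f^{n/2}y_{i+1})\le D\delta_0\,e^{-\g(n/2-1)}=:\e .
$$
Thus the segments $f^{n/2}y_i,\dots,f^{3n/2-1}y_i$, $\,0\le i<\ell$, form a closed
$\e$-pseudo-orbit in $Z$ of length $k=\ell n$. For large $n$ we have
$\log k\le2\eta n/\log n$, and \eqref{pseudo} gives an orbit $O$ with $|O|\le k$ and
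$\Delta(O)\le e^{-\a\g n/3}$.

Let $j=\lceil3\eta n/\log n\rceil$. Then $2^j\ge k$, and $j\log j\le4\eta n$ for large $n$.
Therefore
$$
L_j\ge\frac{\a\g n}3\ge\frac{\a\g}{12\eta}\,j\log j .
$$
Since $\eta$ is arbitrary, the proposition follows.
\end{proof}


\section{Random perturbation}

In this section we construct the random function $\psi_\xi$ and estimate the nearly
maximizing measures of $\f+\psi_\xi$. Here $\f$ is only required to be continuous, and
the only property of the system that we use is (H3).

We fix a smooth function $h:[0,\infty)\to[0,1]$ equal to $1$ on $[0,1]$ and to $0$ on
$[2,\infty)$. For each $n\ge1$ we choose a maximal $2^{-n}$-separated set
$\{z_{n,i}:1\le i\le N_n\}$ in $X$ and define
$$
b_{n,i}(x)=h\big(2^n\dist(x,z_{n,i})\big),\qquad b_n=(b_{n,1},\dots,b_{n,N_n}):X\to\R^{N_n}.
$$
By (H3), we have $\log N_n\le Cn$, and at each point at most $C$ of the functions
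$b_{n,i}$ are nonzero, with $C$ independent of $n$. We denote by $|\cdot|$ the Euclidean
norm on $\R^{N_n}$ and by $|\cdot|_\infty$ the maximum norm. For $w\in\R^{N_n}$, the function
$\langle w,b_n\rangle$ is bounded by $C|w|_\infty$ and has Lipschitz constant at most
$C2^n|w|_\infty$. It follows that for $0<\a\le1$
\begin{equation}\label{norms}
\|\langle w,b_n\rangle\|_{C^0}\le C|w|_\infty\quad\text{and}\quad
\|\langle w,b_n\rangle\|_{C^\a}\le C\,2^{\a n}|w|_\infty .
\end{equation}

Let $\xi=(\xi_n)_{n\ge1}$, where $\xi_n$ are independent standard Gaussian vectors in
$\R^{N_n}$. For a fixed $r>0$ we define
\begin{equation}\label{psi}
\psi_\xi=\sum_{n=1}^\infty a_n\langle\xi_n,b_n\rangle,\quad\text{where }\ a_n=n^{-2}\,2^{-rn}.
\end{equation}
The standard bound for a maximum of Gaussian variables gives
\begin{equation}\label{maxgauss}
\E\,|\xi_n|_\infty\le\sqrt{2\log(2N_n)}\le C\sqrt n .
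\end{equation}
Hence $\sum n^{-2}|\xi_n|_\infty$ has finite expectation. By \eqref{norms}, the series
\eqref{psi} almost surely converges absolutely in $C^0(X)$, and if $r=\a\le1$ then also in
$C^\a(X)$.

For a measure $\nu$ we write $b_n(\nu)=\int b_n\,d\nu\in\R^{N_n}$. This vector records the
distribution of $\nu$ at the scale $2^{-n}$.

\begin{proposition}\label{gauss}
Let $\f$ be continuous. For almost every $\xi$ there is $n_0$ such that the following holds
for all $n\ge n_0$. If $\mu$ is a maximizing measure for $\f+\psi_\xi$, $\nu$ is an invariant
probability measure, and a number $t\in[2^{-n^2/2},1]$ satisfies $t\le|b_n(\nu)-b_n(\mu)|$, then
\begin{equation}\label{gap}
\b(\f+\psi_\xi)-\int(\f+\psi_\xi)\,d\nu\,\ge\,n^{-7}\,2^{-rn}\,t^2 .
\end{equation}
\end{proposition}

\begin{proof}
We write $\f_\xi=\f+\psi_\xi$. Let $\eta$ be a standard Gaussian vector in $\R^{N_n}$
independent of $\xi$. For $\sigma>0$ we consider the average gain from an additional
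perturbation at the scale $2^{-n}$,
$$
G_{n,\sigma}(\xi)=\E_\eta\,\b\big(\f_\xi+\sigma a_n\langle\eta,b_n\rangle\big)-\b(\f_\xi).
$$

First we estimate it from below. Let $\mu$ and $\nu$ be as in the statement, let $\Gamma$ be
the left side of \eqref{gap}, and let $v=b_n(\nu)-b_n(\mu)$. Integrating the perturbed function
with respect to $\mu$ and to $\nu$, we obtain
$$
\b\big(\f_\xi+\sigma a_n\langle\eta,b_n\rangle\big)-\b(\f_\xi)\ge
\sigma a_n\langle\eta,b_n(\mu)\rangle+\max\{0,\ \sigma a_n\langle\eta,v\rangle-\Gamma\}.
$$
The first term on the right has mean zero, and
$\E_\eta\max\{0,\langle\eta,v\rangle\}=|v|/\sqrt{2\pi}\ge|v|/3$. Therefore
\begin{equation}\label{below}
G_{n,\sigma}(\xi)\ge0\quad\text{and}\quad G_{n,\sigma}(\xi)\ge\sigma a_n|v|/3-\Gamma .
\end{equation}

Now we estimate it from above. The additional perturbation replaces $\xi_n$ by
$\xi_n+\sigma\eta$. This vector has the same distribution as $\sqrt{1+\sigma^2}\,\xi_n$, and
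both are independent of the vectors $\xi_l$ with $l\ne n$. Since $\b$ is $1$-Lipschitz with
respect to the $C^0$ norm, \eqref{norms} and \eqref{maxgauss} give
$$
\begin{aligned}
\E\,G_{n,\sigma}&=\E\Big[\,\b\Big(\f_\xi+\big(\sqrt{1+\sigma^2}-1\big)\,a_n\langle\xi_n,b_n\rangle\Big)-\b(\f_\xi)\Big]\\
&\le\frac{\sigma^2}2\,a_n\,\E\,\|\langle\xi_n,b_n\rangle\|_{C^0}\le C\sigma^2a_n\sqrt n .
\end{aligned}
$$
As $G_{n,\sigma}\ge0$, Markov's inequality shows that
\begin{equation}\label{above}
G_{n,\sigma}(\xi)\le n^4\sigma^2a_n\quad\text{for all }\sigma\in\{2^{-l}:\,0\le l\le n^2\}
\end{equation}
outside of an event of probability at most $C(n^2+1)\,n^{-7/2}$. These probabilities are
summable, so for almost every $\xi$ the inequalities \eqref{above} hold for all large $n$.
We emphasize that \eqref{above} does not involve $\mu$, $\nu$, or $t$.

Given $t$, we take the power of two $\sigma$ with $t/(12n^4)<\sigma\le t/(6n^4)$. For large $n$
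it belongs to the set in \eqref{above}, because $2^{-n^2/2}\le t\le1$. Combining \eqref{below}
and \eqref{above}, we obtain
$$
\Gamma\ge\sigma a_n\Big(\frac t3-n^4\sigma\Big)\ge\frac{a_nt^2}{72\,n^4}=\frac{2^{-rn}t^2}{72\,n^6},
$$
which implies \eqref{gap} for $n\ge72$.
\end{proof}

We will apply this to periodic measures. Let $\rho_n=3\cdot2^{-n}$ and let $U_n(O)$ be the closed
$\rho_n$-neighborhood of a periodic orbit $O$. The important feature of the next estimate is that
the period of $O$ does not appear in it.

\begin{corollary}\label{key}
Let $\f$ be continuous. For almost every $\xi$ and all sufficiently large $n$ the following holds.
If $\mu$ is a maximizing measure for $\f+\psi_\xi$ and $O$ is a periodic orbit whose distinct
points are more than $2\rho_n$ apart, then
\begin{equation}\label{keyeq}
\mu\big(X\setminus U_n(O)\big)^2\le\max\big\{\,n^7\,2^{rn}\Delta(O),\ 2^{-n^2/2}\,\big\},
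\end{equation}
where the deficit is taken with respect to $\f+\psi_\xi$.
\end{corollary}

\begin{proof}
Let $m=\mu(X\setminus U_n(O))$. We may assume that $m^2>2^{-n^2/2}$. For each $o\in O$ we choose an
index $i(o)$ with $\dist(o,z_{n,i(o)})\le2^{-n}$. The function $b_{n,i(o)}$ equals $1$ at $o$ and
vanishes outside of the ball of radius $\rho_n$ around $o$. These balls are disjoint. Hence the
indices $i(o)$ are distinct, and the function $\sum_ob_{n,i(o)}$ equals $1$ on $O$, is at most $1$
everywhere, and vanishes outside of $U_n(O)$. It follows that the $|O|$ coordinates of
$b_n(\mu_O)-b_n(\mu)$ with indices $i(o)$ add up to at least $m$. By the Cauchy--Schwarz inequality,
$$
|b_n(\mu_O)-b_n(\mu)|\ge m\,|O|^{-1/2}=:t .
$$
For large $n$ we have $|O|\le N_n\le2^{n^2/2}$, and so $2^{-n^2/2}\le t\le1$. Now \eqref{gap} with
$\nu=\mu_O$ becomes
$$
\frac{\Delta(O)}{|O|}\ge n^{-7}\,2^{-rn}\,\frac{m^2}{|O|},
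$$
which yields \eqref{keyeq}.
\end{proof}


\section{Proof of Theorem \ref{main}}

We will deduce Theorems \ref{main} and \ref{smooth} from the following statement.

\begin{theorem}\label{general}
Let $(X,f)$ be a hyperbolic system, let $r>0$, let $\psi_\xi$ be given by \eqref{psi}, and let $\f$ be
continuous. Then for almost every $\xi$ the following holds: if $\f+\psi_\xi$ is H\"older continuous and
has the splitting property with exponent $r$, then it is periodically maximized.
\end{theorem}

The rest of the argument is deterministic. We fix $\xi$ for which Corollary \ref{key} holds and for which
$\f+\psi_\xi$ is $\a$-H\"older for some $\a>0$ and has the splitting property with exponent $r$. We use
the notation of Section 2 for the function $\f+\psi_\xi$. In particular, $\mu$ is an ergodic maximizing
measure for it and $Z$ is the support of $\mu$. The constants may now depend on $\xi$.

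\subsection{Preliminary results}
Let $\La\ge1$ be a Lipschitz constant of $f$. We show that if $\mu$ is concentrated near a periodic
orbit, then there is an orbit of comparable period with a very small deficit.

\begin{lemma}\label{improve}
Let $n$ and $q$ be sufficiently large integers. Let $O$ be a periodic orbit whose distinct points are
more than $(\La+1)\rho_n$ apart, and suppose that $\mu(X\setminus U_n(O))\le1/(8q)$.
\begin{itemize}
\item[{\bf(i)}] There is a periodic orbit $O'$ with $|O'|\le2|O|$ and $\Delta(O')\le C|O|\,e^{-\a\g q}$.
\item[{\bf(ii)}] If $q\ge|O|$, then $\Delta(O)\le C|O|\,e^{-\a\g q}$.
\end{itemize}
\end{lemma}

\begin{proof}
We may assume that $\rho_n\le\delta_0$ and $2De^{-\g q}\le1$. Suppose that $x$ is within $\rho_n$ of
$o\in O$ and $fx$ is within $\rho_n$ of $o'\in O$. Then $\dist(fo,o')\le(\La+1)\rho_n$, and so $o'=fo$.
Consequently, for any $T\ge0$ the set $Z\cap\bigcap_{i=0}^Tf^{-i}U_n(O)$ is the union over $o\in O$ of
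the sets
$$
Y_o^T=\{x\in Z:\ \dist(f^ix,f^io)\le\rho_n\ \text{ for }i=0,\dots,T\}.
$$
If $T\le3q$, this union has measure at least $1-(3q+1)/(8q)\ge1/2$.

{\bf(i)} We take $T=2q$ and a point $o\in O$ with $\mu(Y_o^T)\ge1/(2|O|)$. Two of the sets $f^{-i}Y_o^T$,
$\,0\le i\le2|O|$, must intersect. Hence there are $x\in Y_o^T$ and $1\le k\le2|O|$ with $f^kx\in Y_o^T$.
By (H1), both $f^qx$ and $f^{q+k}x$ are within $D\delta_0e^{-\g q}$ of $f^qo$. Thus the points
$f^qx,\dots,f^{q+k-1}x$ form a closed $\e$-pseudo-orbit in $Z$ with $\e=2D\delta_0e^{-\g q}$, and the
claim follows from \eqref{pseudo}.

{\bf(ii)} We take $T=3q$ and a point $x$ in one of the sets $Y_o^T$. By (H1),
$$
\dist(f^ix,f^io)\le D\delta_0\,e^{-\g q}\quad\text{for }q\le i\le q+|O| .
$$
Let $g=\f+\psi_\xi-\b$ and let $u$ be given by Lemma \ref{cob}. Then
$$
\Delta(O)=-S_{|O|}\,g(f^qo)\le\big|u(f^{q+|O|}x)-u(f^qx)\big|+C|O|\,e^{-\a\g q}.
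$$
Both $f^{q+|O|}x$ and $f^qx$ are within $D\delta_0e^{-\g q}$ of $f^qo$, and the claim follows from
H\"older continuity of $u$.
\end{proof}

\subsection{Finding a periodic maximizing measure}
Suppose that no periodic measure is maximizing. Then the numbers $L_j$ in \eqref{Lj} are finite, and they
tend to infinity by Proposition \ref{rate}. We consider only $j$ so large that $L_{j-1}\ge1$, and we set
$\tau_j=L_j-L_{j-1}$. We call an index $j$ {\em steep} if
\begin{equation}\label{steep}
L_j\ge j\quad\text{and}\quad\tau_j\ge40\log L_j .
\end{equation}

\vskip.1cm
\noindent{\bf Step 1.} {\em There are arbitrarily large steep indices.}

Suppose that there are no steep indices $j>j_0$, where $j_0\ge3$. We choose $K\ge40$ so large that
$L_{j_0}\le Kj_0\log j_0$ and $K\log j>40\log(Kj\log j)$ for all $j\ge3$. By Proposition \ref{rate}, there
is a smallest $j>j_0$ with $L_j>Kj\log j$. This index is not steep and $L_j\ge j$, so $\tau_j<40\log L_j$.
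Since $t-40\log t$ increases for $t\ge40$, we obtain
$$
L_{j-1}>L_j-40\log L_j\ge Kj\log j-40\log(Kj\log j)>K(j-1)\log j .
$$
This contradicts the choice of $j$ and $K$.

\vskip.1cm
\noindent{\bf Step 2.} {\em Let $j$ be a sufficiently large steep index and let $O_j$ be a periodic orbit
with $|O_j|\le2^j$ and $\Delta(O_j)=\Delta_j$. Then the assumptions of Lemma \ref{improve} hold for $O_j$
with some large $n$ and with $q=q_j:=\lfloor e^{\tau_j/8}/8\rfloor$.}

Let $n$ be the smallest integer with $2^{-rn}\le(\Delta_{j-1}\Delta_j)^{1/2}$. Since $1\le L_{j-1}\le L_j$,
we have
\begin{equation}\label{n}
C^{-1}L_j\le n\le CL_j,\qquad2^{-rn}\le e^{-\tau_j/2}\Delta_{j-1},\qquad2^{rn}\Delta_j\le2^re^{-\tau_j/2}.
\end{equation}
In particular, $n$ is large when $j$ is, and so is $q_j$ by \eqref{steep}.

Suppose that two distinct points of $O_j$ are at distance at most $(\La+1)\rho_n$. The splitting property
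gives an orbit of period at most $2^{j-1}$ and deficit at most $\Delta_j+Cn2^{-rn}$. Using \eqref{n} and
\eqref{steep} we obtain
$$
\Delta_{j-1}\le\Delta_j+Cn\,2^{-rn}\le\big(e^{-\tau_j}+CL_j\,e^{-\tau_j/2}\big)\Delta_{j-1}
\le\big(L_j^{-40}+CL_j^{-19}\big)\Delta_{j-1},
$$
which is impossible for large $j$. Thus distinct points of $O_j$ are more than
$(\La+1)\rho_n\ge2\rho_n$ apart, and Corollary \ref{key} applies. For large $j$, the two terms on the right
side of \eqref{keyeq} satisfy
$$
n^7\,2^{rn}\Delta_j\le CL_j^7\,e^{-\tau_j/2}\le CL_j^{-3}\,e^{-\tau_j/4}\le e^{-\tau_j/4}
\quad\text{and}\quad2^{-n^2/2}\le e^{-L_j}\le e^{-\tau_j/4}.
$$
We conclude that $\mu(X\setminus U_n(O_j))\le e^{-\tau_j/8}\le1/(8q_j)$.

\vskip.1cm
\noindent{\bf Step 3.} {\em We obtain a contradiction.}

Let $j$ be a large steep index. By Step 2 and Lemma \ref{improve}(i), there is an orbit of period at most
$2^{j+1}$ and deficit at most $C2^je^{-\a\g q_j}$. Since $q_j\ge L_j^5/16$ and $j\le L_j$, for large $j$ we get
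$$
L_{j+1}\ge\a\g\,q_j-j-C\ge L_j^2\ge j^2 .
$$
It follows that $\tau_{j+1}\ge L_{j+1}/2$. Hence the index $j+1$ is also steep, and
$$
q_{j+1}\ge\frac1{16}\,e^{L_{j+1}/16}\ge\frac1{16}\,e^{j^2/16}\ge2^{j+1}\ge|O_{j+1}| .
$$
Now Step 2 for the index $j+1$ allows us to apply Lemma \ref{improve}(ii) to the orbit $O_{j+1}$. Its deficit
is $e^{-L_{j+1}}$, so we obtain
$$
L_{j+1}\ge\a\g\,q_{j+1}-(j+1)-C\ge\frac{\a\g}{16}\,e^{L_{j+1}/16}-L_{j+1}-C .
$$
This is false for large $j$ because $L_{j+1}\to\infty$. We conclude that there is a periodic orbit $O$ with
$\Delta(O)=0$.

\subsection{Uniqueness and prevalence}\label{end}
Let $\nu$ be any maximizing measure for $\f+\psi_\xi$. For all large $n$, Corollary \ref{key} applies to the
orbit $O$ just found and gives $\nu(X\setminus U_n(O))\le2^{-n^2/4}$. The sets $X\setminus U_n(O)$ increase to
$X\setminus O$, so $\nu(O)=1$ and $\nu=\mu_O$. This completes the proof of Theorem \ref{general}.

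To prove Theorem \ref{main} we take $r=\a$ and $\f\in C^\a(X)$. Almost surely $\f+\psi_\xi$ belongs to $C^\a(X)$,
and by Lemma \ref{holder split} it has the splitting property with exponent $\a$. By Theorem \ref{general}, it is
almost surely periodically maximized.

It remains to verify the formal requirements of Definition \ref{prev}. The set $\P$ of periodically maximized
functions is Borel in $C^0(X)$, and hence its intersection with $C^\a(X)$ is Borel. Indeed, there are countably many
periodic orbits $O$, and $\mu_O$ is the unique maximizing measure of $\f$ if and only if for every $l\ge1$
$$
\int\f\,d\mu_O>\sup\Big\{\int\f\,d\nu:\ \nu\text{ is invariant and }\int\dist(x,O)\,d\nu(x)\ge1/l\Big\}.
$$
Here the set of measures $\nu$ is compact, and the inequality is an open condition on $\f$. Finally, the
distribution of $\psi_\xi$ is a Borel probability measure on the separable closed subspace of $C^\a(X)$ spanned by
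the functions $b_{n,i}$. Therefore it gives positive measure to some compact set, and we take $\mathfrak m$ to be
its normalized restriction to this set.
\qed


\section{Proofs of Theorem \ref{smooth} and Corollary \ref{cocycles}}

\subsection{Proof of Theorem \ref{smooth}}
We embed $M$ smoothly into some $\R^d$ and use the Euclidean distance on $X$. This is a bi-Lipschitz change of
the metric, so $(X,f)$ remains a hyperbolic system. The functions $b_{n,i}(x)=h(2^n|x-z_{n,i}|)$ are now smooth on
$\R^d$, and a bounded number of them are nonzero at each point. Hence
$$
\|\langle w,b_n\rangle\|_{C^r(M)}\le C\,2^{rn}|w|_\infty\quad\text{for }1\le r\le2,
$$
and the series \eqref{psi} converges almost surely in $C^r(M)$. By Theorem \ref{general} and the argument in
Section \ref{end}, it suffices to show that every $\f\in C^r(M)$ has the splitting property with exponent $r$.
For $r=1$ this is Lemma \ref{holder split}, which proves (i).

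Now let $f$ be as in (ii) or (iii), let $r=1+s$ with $0<s\le1$, and let $\f\in C^r(M)$. We will show that the terms
of first order in \eqref{R} cancel. Let $\Pi^s_x$ and $\Pi^u_x$ be the projections given by the hyperbolic splitting
$T_xM=E^s_x\oplus E^u_x$, $\,x\in X$. For a one-form $\omega$ on $M$ and $i\ge0$ we set
$$
(\T_i\,\omega)_x=\omega_{f^ix}\circ Df^i_x\circ\Pi^s_x\quad\text{and}\quad
(\T'_i\,\omega)_x=\omega_{f^{-i}x}\circ Df^{-i}_x\circ\Pi^u_x .
$$
With respect to the $C^0$ norms, these operators have norms at most $Ce^{-\kappa i}$ for some $\kappa>0$. Therefore
$$
\zeta=\sum_{i\ge1}\T'_i\,d\f-\sum_{i\ge0}\T_i\,d\f
$$
is a continuous field of covectors on $X$, and shifting the indices shows that
\begin{equation}\label{twisted}
\zeta_{fx}\circ Df_x-\zeta_x=d\f_x\quad\text{for all }x\in X .
\end{equation}
We regard $\zeta_x$ as a functional on $\R^d$ that vanishes on the orthogonal complement of $T_xM$. We claim that for
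$s\le r_0-1$ and $x,y\in X$ with $0<|x-y|\le\delta_1$
\begin{equation}\label{zeta}
\|\zeta_x-\zeta_y\|\le C\,|x-y|^s\log(1/|x-y|).
\end{equation}

In case (ii) the hyperbolic splitting is $s_1$-H\"older on $X$ for some $0<s_1<1$ \cite[Section 19.1]{KH}. Hence the norms
of $\T_i$ and $\T'_i$ with respect to the $C^{s_1}$ norms are at most $CK^i$ for some $K$. By interpolation, for
$0<s\le s_1$ their norms with respect to the $C^s$ norms are at most $Ce^{-\kappa i(1-s/s_1)}K^{is/s_1}$. These numbers
are summable for all $s$ up to some $s_0>0$ depending only on $f$. For such $s$ the field $\zeta$ is $s$-H\"older, and
we take $r_0=1+s_0$.

In case (iii) the splitting is $C^1$ \cite[Section 19.1]{KH}. Let $e$ be a unit vector field spanning $E^s$, defined
up to sign, and write $\Pi^s_x=e(x)\otimes e^*(x)$. Then locally
$$
(\T_i\,\omega)_x=\pm\,J_i(x)\;\omega_{f^ix}\big(e(f^ix)\big)\;e^*(x),\quad\text{where }\
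J_i(x)=\prod_{l=0}^{i-1}\big\|Df|_{E^s_{f^lx}}\big\| .
$$
The differential of $\log J_i$ at $x$ has norm at most $C\sum_{l<i}\|Df^l_x\|\le C\|Df^i_x\|$, and preservation of area
implies that $J_i(x)\,\|Df^i_x\|\le C$. It follows that $\|\T_i\,\omega\|_{C^1}\le C\|\omega\|_{C^1}$ for all $i$, and the
same holds for $\T'_i$ by reversing time. For $s<1$, interpolation shows that $\zeta$ is $s$-H\"older. For $s=1$ we obtain
$$
\|\zeta_x-\zeta_y\|\le C\sum_{i\ge0}\min\{|x-y|,\,e^{-\kappa i}\}\le C\,|x-y|\log(1/|x-y|).
$$
This proves \eqref{zeta} in both cases.

Since $f$ is $C^2$ and $\zeta$ is bounded, Taylor's formula and \eqref{twisted} give, for $x,z\in X$,
\begin{equation}\label{taylor}
\f(z)-\f(x)=\zeta_{fx}(fz-fx)-\zeta_x(z-x)+O(|z-x|^r).
\end{equation}
Let $x$, $y=f^kx$, $p$, and $p'$ be as in the proof of Lemma \ref{holder split}, and let $\e=|x-y|$. We add up the equations
\eqref{taylor} for the pairs $(f^ix,f^ip)$, $\,0\le i<k$. The main terms telescope, and by \eqref{close} the errors add up to
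$O(\e^r)$. Using \eqref{zeta} and $|p-y|\le C\e$, we get
$$
\begin{aligned}
S_k\f(p)-S_k\f(x)&=\zeta_y(p-y)-\zeta_x(p-x)+O(\e^r)\\
&=\zeta_x(x-y)+O\big(\e^r\log(1/\e)\big).
\end{aligned}
$$
In the same way,
$$
S_{k'}\f(p')-S_{k'}\f(y)=\zeta_y(y-x)+O\big(\e^r\log(1/\e)\big).
$$
Adding these two equations and using \eqref{zeta} once more, we see that the quantity $R$ in \eqref{R} satisfies
$|R|\le C\e^r\log(1/\e)$. The proof of Lemma \ref{holder split} now gives the splitting property with exponent $r$.
\qed

\subsection{Proof of Corollary \ref{cocycles}}
In each case we find $\f\in C^\a(X)$ such that
\begin{equation}\label{scalar}
\la(\A,\mu)=\int\f\,d\mu\quad\text{for every ergodic }\mu .
\end{equation}
In case (ii) all Lyapunov exponents of $\mu$ coincide, and we take $\f=(\dim V)^{-1}\log|\det A|$.

In case (i) we take $\f(x)=\log\|A(x)|_{E_x}\|$. By \eqref{dom} and continuity of the splitting,
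$\log\|\A^n_x\|-S_n\f(x)$ is uniformly bounded, which gives \eqref{scalar}. To see that $\f$ is $\a$-H\"older, we recall the
standard argument for H\"older continuity of $E$. Let $\Pi_x$ be the projection to $E_x$ along $F_x$. For nearby points $x,y$ we set
$$
\vartheta(x,y)=\|v-\Pi_xv\|\,/\,\|\Pi_xv\|,\quad\text{where }0\ne v\in E_y .
$$
We choose $\theta_1$ with $\theta<\theta_1<\La_-^{-\a}$ and then $N$ with $C\theta^N\le\theta_1^N/2$, where $C$ is the constant in
\eqref{dom}. Since $\|\A^N_y-\A^N_x\|\le C'\dist(x,y)^\a$, there is $\e_0>0$ such that $\dist(x,y)\le\e_0$ implies
$$
\vartheta(x,y)\le1\quad\text{and}\quad\vartheta(f^Nx,f^Ny)\le\theta_1^N\,\vartheta(x,y)+C''\dist(x,y)^\a .
$$
Suppose that $0<\e=\dist(x,y)\le\e_0$, and let $l$ be the largest integer with $\La_-^{Nl}\e\le\e_0$. Iterating the last inequality
starting from $f^{-Nl}x$ and $f^{-Nl}y$, and using $\theta_1\La_-^\a<1$, we obtain
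$$
\vartheta(x,y)\le\theta_1^{Nl}+C''\sum_{i=1}^l\theta_1^{N(i-1)}\big(\La_-^{Ni}\e\big)^\a=O(\e^\a).
$$
Thus $E$ is $\a$-H\"older, and so is $\f$.

By \eqref{scalar}, the cocycle $\B$ generated by $e^\psi A$ satisfies $\la(\B,\mu)=\int(\f+\psi)\,d\mu$ for every ergodic $\mu$.
A translate of a prevalent set is prevalent, so by Theorem \ref{main} the function $\f+\psi$ is periodically maximized for a
prevalent set of $\psi$. For such $\psi$, the exponent $\la(\B,\mu)$ is maximal at exactly one ergodic measure $\mu_O$. If $p=f^kp$
lies on $O$, then $k\,\la(\B,\mu_O)$ is the logarithm of the spectral radius of $\B^k_p$. Finally,
$\lim_n\frac1n\log\sup_x\|\B^n_x\|$ equals the supremum of $\la(\B,\mu)$ over ergodic measures \cite[Theorem 1]{Sch}, and the
corollary follows.
\qed


\end{document}
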